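\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{pro}[thm]{Proposition}
\newtheorem{problem}[thm]{Problem}
\newcommand{\CSP}{\operatorname{CSP}}
\newcommand{\vm}{\mathsf{varmem}}
\newcommand{\SP}{\mathsf{SP}}
\newcommand{\V}{\mathsf{V}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bB}{\mathbf{B}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bD}{\mathbf{D}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\XX}{\mathbb{X}}
\newcommand{\DD}{\mathbb{D}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\first}{\mathsf{first}}
\newcommand{\last}{\mathsf{last}}
\newcommand{\nxt}{\mathsf{next}}
\newcommand{\acc}{\mathsf{acc}}
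\newcommand{\upp}{\mathsf{up}}
\newcommand{\mate}{\mathsf{mate}}

\begin{document}

\title[Dichotomy for quasivarieties but not varieties]{A dichotomy for quasivarieties and its failure for varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the homomorphism problem for any finite structure, with operations as well as relations, is in \texttt{P} or is \texttt{NP}-complete, and that the same holds for membership in the quasivariety that it generates. For varieties we prove the opposite extreme: every language in \texttt{2EXPTIME} is polynomial time equivalent to the membership problem for the variety of some finite algebra. If $\texttt{P}\neq\texttt{NP}$, then dichotomy fails even for finite semigroups and monoids, and no algorithm recognises those with tractable variety membership.
\end{abstract}

\maketitle

A fixed finite algebra $\bA$ poses three basic questions about a finite input $\bB$. Is there a homomorphism from $\bB$ to $\bA$? Does $\bB$ embed in a direct power of $\bA$? Is $\bB$ a quotient of a subalgebra of such a power? These are the constraint satisfaction problem $\CSP(\bA)$, the membership problem for the universal Horn class $\SP(\bA)$, and the membership problem $\vm(\bA)$ for the variety $\V(\bA)$. The first two also make sense when $\bA$ carries relations. In this article we determine, up to polynomial time equivalence, which complexities occur in each of the three families.

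For relational structures the first question is settled by the dichotomy theorem of Bulatov \cite{bul} and Zhuk \cite{zhu}. Operations change the problem, because the input has to supply complete tables. For example, the graph of the Boolean operation NOR is an \texttt{NP}-complete template, but the homomorphisms from a given algebra to $\langle\{0,1\};\mathrm{NOR}\rangle$ can be listed in polynomial time \cite{BDM}. Feder, Madelaine and Stewart \cite{FMS} reduced the case of unary operations to the relational one. Barto, DeMeo and Mottet \cite{BDM} began a systematic study and classified the two-element structures. Barto and Mottet \cite{BM} then described the algebras admitting only polynomially many homomorphisms, and recorded the general classification as an open problem.

The second question asks for enough homomorphisms to separate everything that is separate in $\bB$. This is the flexible satisfaction studied by Jackson \cite{jac}, which is our point of departure. Ham and Jackson \cite{HJ} classified the problem for relational cores, and an extension to all finite relational structures, joint with Barto, is announced in \cite{jac}. Neither result covers quasivarieties of algebras.

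The third question has been approached mainly through examples. It always lies in \texttt{2EXPTIME}, by Bergman and Slutzki \cite{BS}. Sz\'ekely \cite{sze} found an \texttt{NP}-complete case and Kozik \cite{koz} a \texttt{2EXPTIME}-complete one, while Ham and Jackson \cite{HJ2} showed that every nontrivial finite relational CSP is equivalent to a problem of this form. Amongst semigroups, \texttt{NP}-hard examples were given by Jackson and McKenzie \cite{JM}, and the main theorem of \cite{jac} adds the six-element Brandt monoid. There are also co-\texttt{NP}-complete examples, due to Kl\'{\i}ma, Kunc and Pol\'ak \cite{KKP}, and recent \texttt{DP}-hard ones \cite{jac26}. These results leave open the possibility of a classification into a short list of standard complexity classes. We show that there is no such classification.

\subsection*{Results and structure}
Part~\ref{part:one} proves the two dichotomies. For every finite structure $\bA$, the problem $\CSP(\bA)$ is in \texttt{P} or is \texttt{NP}-complete (Theorem~\ref{thm:csp}), and so is membership in $\SP(\bA)$ (Theorem~\ref{thm:sp}). In both cases the criterion is effective. The key step is to find a congruence that is coarse enough for homomorphisms to be listed modulo it, yet fine enough for the remaining problem to be relational.

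Part~\ref{part:two} shows that every language in \texttt{2EXPTIME} is equivalent to $\vm(\bA)$ for some finite algebra $\bA$ (Theorem~\ref{thm:universal}). So the upper bound of Bergman and Slutzki is the only restriction. The proof is self-contained and has Kozik's theorem as a special case.

Part~\ref{part:three} concerns monoids and semigroups, which need a different method. Here we do not obtain every degree. We do show that, if $\texttt{P}\neq\texttt{NP}$, there are infinitely many pairwise incomparable variety membership problems strictly between \texttt{P} and the co-\texttt{NP}-complete problems, and that tractability is undecidable (Corollary~\ref{cor:monoid}).

All signatures are finite, and inputs are given by their full tables. Reductions run in polynomial time. We often use the fact that the congruence generated by a set of pairs can be computed in polynomial time.

\part{Homomorphisms and universal Horn classes}\label{part:one}

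\section{A congruence that can be guessed}\label{sec:rho}
Fix a finite structure $\bC$. A \emph{polynomial} of $\bC$ is an operation given by a term in which elements of $C$ may appear as constants. A \emph{test} is a pair $(t,U)$, where $t$ is a binary polynomial and $U\subseteq C$ contains the range of $t$. An element $a$ \emph{passes} the test if $t(u,a)=u$ for all $u\in U$. Write $a\mathrel{\rho}b$ when $a$ and $b$ pass the same tests. If $(t,U)$ is a test and $p$ is a unary polynomial, then $(t(x,p(y)),U)$ is a test. Hence $\rho$ is a congruence.

The first lemma combines the ideas behind the algorithms for semilattices and for groups in \cite{BM}, applying them to an action on tuples. To \emph{guess} an object will mean to run through polynomially many possibilities for it.

\begin{lem}\label{lem:list}
Given $\bB$, one can compute in polynomial time a list of maps $B\to C/\rho$ that includes $b\mapsto h(b)/\rho$ for every surjective homomorphism $h\colon\bB\to\bC$.
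\end{lem}
\begin{proof}
There are finitely many tests, so it suffices to fix a test $(t,U)$ and guess the set of $y\in B$ for which $h(y)$ passes it.

Guess a map $\sigma\colon C\to B$ with $h\sigma$ the identity. Replacing each constant $c$ in a term for $t$ by $\sigma(c)$ gives a polynomial $t'$ of $\bB$ with $h(t'(x,y))=t(h(x),h(y))$. Let $y\in B$ act on $B^U$ by $(z\cdot y)(u)=t'(z(u),y)$, and let $\pi_y\colon U\to U$ be the map $u\mapsto t(u,h(y))$. For each $z$ reachable from $\sigma|_U$ under this action, $\lambda(z):=h\circ z$ maps $U$ into $U$, and
\[
\lambda(z\cdot y)=\pi_y\circ\lambda(z).
\]
Call $y$ \emph{good} if $\pi_y$ is a permutation. In the digraph given by the action of the good elements, choose a terminal strong component $Z$ reachable from $\sigma|_U$, and a point $z_0\in Z$. Then $\lambda(z)$ is a permutation for every $z\in Z$.

If $y$ is good, then $z_0$ is reachable from $z_0\cdot y$. If $y$ is not good, then $\lambda(z)$ is noninjective for every $z$ reachable from $z_0\cdot y$ using arbitrary elements of $B$, so $z_0$ is not reachable. Thus after guessing $z_0$ we can compute the good elements, and with them the set $Z$.

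It remains to find $\pi_y$ for good $y$. For $z\in Z$ choose a word $w_z$ in the good elements with $z_0\cdot w_z=z$, and put $z*z'=z'\cdot w_z$. The map $\mu(z)=\lambda(z)\circ\lambda(z_0)^{-1}$ satisfies
\[
\mu(z*z')=\mu(z)\circ\mu(z'),\qquad \mu(z_0\cdot y)=\pi_y .
\]
So $\mu$ factors through the largest quotient of $\langle Z;*\rangle$ that is associative and satisfies $x^ey\approx y\approx yx^e$, where $e=|U|!$. This quotient is a group, and can be computed in polynomial time. A greedy choice gives it a generating set of size at most $\log_2|Z|$. There are at most $e^{\log_2|Z|}$ possibilities for $\mu$ on these generators, so we may guess $\mu$. Finally, $h(y)$ passes the test exactly when $y$ is good and $\pi_y$ is the identity.
\end{proof}

The next lemma belongs to the circle of ideas of Kearnes and Kiss \cite{KK}, who characterised bounded essential arity by way of strong nilpotence. We give a direct proof.

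\begin{lem}\label{lem:arity}
There is a number $k\geq1$, computable from $\bC$, such that the restriction of any polynomial to a product of $\rho$-classes depends on at most $k$ variables.
\end{lem}
\begin{proof}
Giving each occurrence of a variable its own name, with the same range, cannot decrease the number of essential variables. So assume that no variable is repeated in the term. Call a node of the term \emph{branching} if at least two of its immediate subterms contain essential variables. The arities of the basic operations are bounded, so it is enough to bound the number $m$ of branching nodes on the path from an essential variable $x$ to the root.

Such a path expresses the polynomial as $t_m\circ\dots\circ t_1(x)$, where $t_i$ has a tuple of parameters $\bar y_i$. These tuples are disjoint and each contains an essential variable. For $0\le i<j\le m$, let $E_{ij}$ be the set of maps $C\to C$ obtained from $t_j\circ\dots\circ t_{i+1}$ as the parameters range over their classes. If $m$ is large, Ramsey's theorem gives $i_0<i_1<i_2<i_3$ for which all six of these sets are equal, say to $E$. Then $EE=E$.

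Let $e,f\in E$ with $e$ idempotent, and put $U=e(C)$. The maps $e$ and $f$ arise from one polynomial $q(x,\bar y)$ by $\rho$-related choices of $\bar y$. The range of $eq$ lies in $U$, and $ee$ is the identity on $U$. Changing one parameter at a time and using the definition of $\rho$, we find that $ef$ is the identity on $U$. That is, $efe=e$. So for idempotents $e,e'\in E$ and any $s\in E$,
\[
ese'=es(e'ee')=\big(e(se')e\big)e'=ee'.
\]
As $E$ is a finite semigroup with $E=E^n$ for all $n$, each of its elements has the form $g_1eg_2$ with $g_1,e,g_2\in E$ and $e$ idempotent. It follows that for $g,f,g'\in E$ the product $gfg'$ does not depend on $f$. But then no variable of $\bar y_{i_2}$ is essential, a contradiction.
\end{proof}

\section{The homomorphism problem}\label{sec:csp}
We use the relational dichotomy in the following form.

\begin{thm}[\cite{bul,zhu}, with \cite{BJK,BOP}; see also \cite{bod}]\label{thm:BZ}
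For a finite relational structure $\DD$, exactly one of the following holds.
\begin{enumerate}[\rm(a)]
\item $\DD$ has a polymorphism satisfying $s(x,y,z,x)\approx s(y,x,y,z)$. In this case $\CSP(\DD)$ is in \texttt{P}.
\item For some $n$, primitive positive formulas over $\DD$ define a structure on $D^n$ that is homomorphically equivalent to the template for 3SAT. In this case $\CSP(\DD)$ is \texttt{NP}-complete.
\end{enumerate}
\end{thm}
We call $\DD$ \emph{hard} in case (b). Condition (a) shows that hardness is decidable.

Keep $\bC$, $\rho$ and $k$ as in Section~\ref{sec:rho}, and let $r\geq 2$ bound the arities of the relations of $\bC$. A \emph{sorted set} is a finite set $X$ with a map $s\colon X\to C/\rho$. Let $\Omega=\prod_{x\in X}s(x)$, and let $\bF(X)$ be the subalgebra of $\bC^\Omega$ generated by the constant functions and the coordinate functions. We denote the latter by the elements of $X$. (A modified free algebra is also used in \cite{BM}, there to obtain many homomorphisms.) By Lemma~\ref{lem:arity}, each element of $\bF(X)$ depends on at most $k$ coordinates. It is a polynomial in these alone, since the others can be replaced by constants. So $\bF(X)$ has polynomial size and can be computed in polynomial time. A sort-preserving map $q\colon X\to Y$ induces a homomorphism $\bF(q)\colon\bF(X)\to\bF(Y)$ that extends $q$ and fixes the constants.

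A \emph{statement} over $X$ is an expression $R(f_1,\dots,f_n)$, where $R$ is a relation symbol or equality and $f_i\in F(X)$. It involves at most $kr$ elements of $X$, so there are finitely many statements up to renaming of variables. Introduce a unary relation symbol for each sort, and an $m$-ary symbol for each statement over a sorted set $\{1,\dots,m\}$ with $1\le m\le kr$. A \emph{presentation} is a finite structure $\XX$ in this relational signature in which every element has exactly one sort and every related tuple has the sorts prescribed by its symbol. In other words, it is a sorted set with a list of statements.

Let $\bB(\XX)$ be the quotient of $\bF(X)$ by the congruence generated by the listed equalities, with the images of the listed tuples as its relations. It can be computed in polynomial time. A homomorphism from $\bB(\XX)$ amounts to an algebra homomorphism from $\bF(X)$ that makes the listed statements true. In particular, a homomorphism $\XX\to\DD$ of presentations induces a homomorphism $\bB(\XX)\to\bB(\DD)$.

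For a finite set $\cA$ of finite structures, let $\CSP(\cA)$ be the class of finite structures having a homomorphism to some member of $\cA$.

\begin{lem}\label{lem:D}
From $\cA$ and $\bC$ one can compute a finite set $\cD_\bC$ of presentations, none admitting a homomorphism to another, such that for all presentations $\XX$,
\[
\bB(\XX)\in\CSP(\cA)\iff\XX\in\CSP(\cD_\bC).
\]
\end{lem}
\begin{proof}
Start with all presentations $\DD$, up to isomorphism, that have at most $|C|\cdot\max_{\bA\in\cA}|A|$ elements and satisfy $\bB(\DD)\in\CSP(\cA)$. The implication from right to left is clear.

Conversely, let $g\colon\bF(X)\to\bA\in\cA$ make the statements of $\XX$ true. Put $q(x)=(s(x),g(x))$, let $\DD$ be the image of $\XX$ under $q$, and let $j\colon D\to X$ choose a preimage of each point. The homomorphisms $g\circ\bF(j)\circ\bF(q)$ and $g$ agree on the generators, so they are equal. Hence $g\circ\bF(j)$ makes the statements of $\DD$ true, and $\DD$ is in our set.

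To finish, discard one at a time any member that maps to another.
\end{proof}

Since no member of $\cD_\bC$ maps to another, for $\DD\in\cD_\bC$ we have
\begin{equation}\label{eq:red}
\XX\in\CSP(\DD)\iff\bB(\XX\sqcup\DD)\in\CSP(\cA).
\end{equation}
An arbitrary instance of $\CSP(\DD)$ either forces two sorts on some variable, and is rejected at once, or becomes a presentation when unconstrained variables are dropped and the implied sorts are added. Say that $\cA$ is \emph{hard} if $\cD_\bC$ has a hard member for some substructure $\bC$ of a member of $\cA$. This is a decidable property of $\cA$.

\begin{thm}\label{thm:csp}
Let $\cA$ be a finite set of finite structures in a signature of operations and relations. If $\cA$ is hard, then $\CSP(\cA)$ is \texttt{NP}-complete. Otherwise $\CSP(\cA)$ is in \texttt{P}.
\end{thm}
\begin{proof}
The problem is in \texttt{NP}, so the first statement follows from \eqref{eq:red}. Suppose that $\cA$ is not hard, and let $\bB$ be an input. For each substructure $\bC$ of a member of $\cA$, and each map $s\colon B\to C/\rho$ listed by Lemma~\ref{lem:list}, form the presentation $\XX_s$ on the sorted set $(B,s)$ whose statements are all $f(b_1,\dots,b_n)=b$ and $R(b_1,\dots,b_n)$ appearing in the tables of $\bB$.

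Sending each $b$ to the corresponding generator is a homomorphism $\bB\to\bB(\XX_s)$. So $\bB\in\CSP(\cA)$ whenever some $\bB(\XX_s)$ is. Conversely, let $h$ be a homomorphism from $\bB$ to a member of $\cA$, with image $\bC$. The map $s(b)=h(b)/\rho$ is on the list, $h$ is a point of the corresponding product $\Omega$, and evaluation at $h$ gives a homomorphism $\bB(\XX_s)\to\bC$. It therefore suffices to test polynomially many structures $\bB(\XX_s)$. Each test takes polynomial time, by Lemma~\ref{lem:D} and Theorem~\ref{thm:BZ}.
\end{proof}

\section{Flexible satisfaction and universal Horn classes}
To pass from homomorphisms to embeddings, we need hard instances whose implied constraints are known in advance. This is the strategy of \cite{jac} and \cite{HJ}. The version we need follows quickly from a construction of Gottlob~\cite{got}.

\begin{lem}\label{lem:flex}
Fix $m\geq1$. From an instance $\phi$ of 3SAT one can compute in polynomial time an equisatisfiable instance $\psi$, and a set $P_Y\subseteq\{0,1\}^Y$ for each set $Y$ of at most $m$ variables of $\psi$, with the following property. If $\phi$ is satisfiable, then there is a nonempty set $H$ of solutions of $\psi$ whose projection to each such $Y$ is $P_Y$.
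\end{lem}
\begin{proof}
Replace each variable by $2m+1$ copies, and each clause by all disjunctions that use $m+1$ copies of each of its literals. An assignment satisfies the resulting formula $\phi'$ exactly when its majority values satisfy $\phi$. So if $\phi$ is satisfiable, every assignment to at most $m$ variables extends to a solution of $\phi'$.

Form $\psi$ by replacing each clause $\ell_1\vee\dots\vee\ell_n$ of $\phi'$ by the clauses
\[
\neg z_0,\qquad z_{i-1}\vee\ell_i\vee\neg z_i\quad(1\le i\le n),\qquad z_n,
\]
in new variables $z_i$. Let $H$ consist of the assignments obtained by taking a solution of $\phi'$, selecting a true literal $\ell_j$ in each clause, and setting $z_i=1$ exactly when $i\geq j$.

Put an assignment to $Y$ in $P_Y$ if one can select a literal in each clause whose new variables meet $Y$, so that the new variables in $Y$ receive their assigned values and the resulting demands on variables of $\phi'$ are consistent. These demands are that the selected literals be true and that the old variables in $Y$ take their assigned values. There are at most $m$ demands, so $P_Y$ is the projection of $H$ when $\phi$ is satisfiable.
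\end{proof}

\begin{thm}\label{thm:sp}
For every finite structure $\bA$, in a signature of operations and relations, membership in the universal Horn class $\SP(\bA)$ is in \texttt{P} or is \texttt{NP}-complete. The same holds for the quasivariety generated by $\bA$. If $\texttt{P}\neq\texttt{NP}$, then one can compute from $\bA$ which case occurs.
\end{thm}
\begin{proof}
The two classes differ at most in the one-element structure with all relations total, which we ignore. Let $R$ be a relation symbol or equality. Add a new constant for each place of $R$, and put $\cA_R=\{(\bA,\bar a)\mid\bar a\notin R^\bA\}$. Then $\bB\in\SP(\bA)$ if and only if $(\bB,\bar b)\in\CSP(\cA_R)$ for all $R$ and all $\bar b\notin R^\bB$. So membership is in \texttt{NP}, and by Theorem~\ref{thm:csp} it is in \texttt{P} if no $\cA_R$ is hard.

Suppose that $\cA_R$ is hard, with witnesses $\bC$ and $\DD\in\cD_\bC$. Fix a homomorphism $g\colon\bB(\DD)\to(\bA,\bar a)\in\cA_R$. Given an instance $\phi$ of 3SAT, apply Lemma~\ref{lem:flex} with $m=3kr$. Using Theorem~\ref{thm:BZ}(b), replace each variable of $\psi$ by $n$ variables and each clause by the corresponding primitive positive formula, identifying variables where equalities demand it. We obtain an instance $\XX$ of $\CSP(\DD)$ that is solvable exactly when $\psi$ is. If its sorts conflict we reject, and otherwise we may take $\XX$ to be a presentation. Put $\bB=\bB(\XX\sqcup\DD)$.

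Fix a homomorphism from the 3SAT template to the structure on $D^n$, and fix witnesses for the quantified variables for each way of satisfying a clause. Every solution $\nu$ of $\psi$ now gives a homomorphism $\XX\to\DD$, whose value at each point is a known function of at most three values of $\nu$. Extend this by the identity on $\DD$, pass to the induced map $\bB\to\bB(\DD)$, and compose with $g$. The result is a homomorphism $g_\nu\colon\bB\to(\bA,\bar a)$, and each $g_\nu(b)$ is a known function of at most $3k$ values of $\nu$.

Consider an atomic assertion $S(b_1,\dots,b_\ell)$ about elements of $B$, with $S$ a relation symbol or equality. The functions for $b_1,\dots,b_\ell$ involve a set $Y$ of at most $m$ variables. \emph{Adopt} the assertion if these functions make it true in $\bA$ at every member of $P_Y$. Let $\bB'$ result from $\bB$ by adding the adopted tuples to the relations and factoring by the congruence generated by the adopted equalities. Let $\bar b$ interpret the new constants in $\bB'$.

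If $\phi$ is satisfiable, the adopted assertions are those true under $g_\nu$ for all $\nu\in H$. So $\bB'$ embeds in $(\bA,\bar a)^H$, and $\bar b\notin R^{\bB'}$. If $\phi$ is unsatisfiable, then $\bB\notin\CSP(\cA_R)$ by \eqref{eq:red}, and hence $\bB'\notin\CSP(\cA_R)$. Thus either $\bar b\in R^{\bB'}$, or the reduct of $\bB'$ to the original signature is outside $\SP(\bA)$.

Our reduction rejects if $\bar b\in R^{\bB'}$, and otherwise outputs this reduct. To reject means to output a fixed finite structure outside $\SP(\bA)$. (If there is none, then membership is trivial, and the argument shows that $\texttt{P}=\texttt{NP}$.)
\end{proof}

\part{Variety membership for general algebras}\label{part:two}

\section{Computation in free Boolean algebras}\label{sec:boolean}
Fix a language $K\subseteq\{0,1\}^*$ and a deterministic machine for it, with one right-infinite tape, that accepts each $w\in K$ in fewer than $\frac12\,2^{2^{|w|}}$ steps. We code a configuration by one symbol per cell, with the state attached to the scanned cell. A function $\delta$ gives the next symbol in a cell from the symbols in that cell and its two neighbours, where cell $0$ is regarded as having a blank $\Box$ on its left. The initial configuration is $\iota\, w\,\Box\Box\cdots$, with $\iota$ a nonaccepting symbol.

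A \emph{word structure} is a finite, possibly empty, structure $\XX$ with unary relations $\first$, $\last$ and binary relations $E_0,E_1$. It is \emph{clean} if it satisfies the following for $a\in\{0,1\}$:
\begin{equation}\label{eq:clean}
\begin{aligned}
\first(x)\And\first(y)&\to x=y,& E_a(x,y)\And E_a(x,z)&\to y=z,\\
\last(x)\And E_a(x,y)&\to\text{false},\quad& E_0(x,y)\And E_1(x,z)&\to\text{false}.
\end{aligned}
\end{equation}
It \emph{spells} $a_1\dots a_n$ if there are $x_0,\dots,x_n$ with $\first(x_0)$, $\last(x_n)$ and $E_{a_i}(x_{i-1},x_i)$ for each $i$. A clean structure spells at most one word, and the $x_i$ are then distinct.

Suppose that each $x\in X$ is assigned an element $\hat x$ of a Boolean algebra. The rules below derive \emph{facts}, whose arguments lie in that Boolean algebra. (They form a Datalog program with Boolean constraints, in the style of \cite{KKR}.) The variables $x,y$ range over $X$, the other arguments range over the Boolean algebra, and $[f,g]$ abbreviates $(\hat y\wedge f)\vee(\neg\hat y\wedge g)$. A line with several conclusions stands for several rules. The first group builds a counter.
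\begin{align*}
\first(x)&\Rightarrow N(\hat x,0),\ N(\hat x,1),\ S(\hat x,0,1)\\
E_a(x,y),\ N(\hat x,f),\ N(\hat x,g)&\Rightarrow N(\hat y,[f,g])\\
E_a(x,y),\ N(\hat x,h),\ S(\hat x,f,g)&\Rightarrow S(\hat y,[h,f],[h,g])\\
E_a(x,y),\ S(\hat x,f,g)&\Rightarrow S(\hat y,[f,1],[g,0])\\
\last(x),\ S(\hat x,f,g)&\Rightarrow\nxt(f,g)
\end{align*}
The second group runs the machine. Here $C_b(t,s)$ is intended to say that cell $s$ holds the symbol $b$ at time $t$.
\begin{align*}
\first(x)&\Rightarrow P(\hat x,0),\ C_\iota(0,0)\\
E_a(x,y),\ P(\hat x,f),\ \nxt(f,g)&\Rightarrow P(\hat y,g),\ C_a(0,g)\\
\last(x),\ P(\hat x,f),\ \nxt(f,g)&\Rightarrow C_\Box(0,g)\\
C_\Box(0,f),\ \nxt(f,g)&\Rightarrow C_\Box(0,g)\\
\nxt(t,t'),\ \nxt(0,h),\ C_c(t,0),\ C_d(t,h)&\Rightarrow C_{\delta(\Box,c,d)}(t',0)\\
\nxt(t,t'),\ \nxt(f,g),\ \nxt(g,h),\qquad&\\
C_b(t,f),\ C_c(t,g),\ C_d(t,h)&\Rightarrow C_{\delta(b,c,d)}(t',g)\\
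C_b(t,f)&\Rightarrow\acc\qquad(b\text{ accepting})
\end{align*}

\begin{lem}\label{lem:program}
Let $\XX$ be clean. If $\XX$ spells a word in $K$, then $\acc$ is derivable under every assignment $x\mapsto\hat x$. If it does not, and the $\hat x$ freely generate a Boolean subalgebra, then $\acc$ is not derivable.
\end{lem}
\begin{proof}
Boolean homomorphisms preserve derivations, so we need only consider free generators. If there is no first element, nothing is derivable. Otherwise let $x_0,x_1,\dots$ be the unique maximal walk from the first element. Distinct elements have distinct hats, so the first argument of each derivable $N$-, $S$- or $P$-fact is some $\hat x_j$. If $\XX$ spells no word, then no $\nxt$-fact is derivable, and the only $C$-fact is $C_\iota(0,0)$.

Suppose that $\XX$ spells $w$, of length $n$. We number the $m_j=2^{2^j}$ elements generated by $\hat x_1,\dots,\hat x_j$. At level $0$ the constants have numbers $0$ and $1$. If $f$ and $g$ have numbers $i$ and $i'$ at level $j-1$, then $[f,g]$, formed with $y=x_j$, has number $im_{j-1}+i'$ at level $j$. The constants $0$ and $1$ come first and last at every level. By induction, $N(\hat x_j,-)$ holds of exactly the elements of level $j$, and $S(\hat x_j,-,-)$ is their successor relation.

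So $\nxt$ is the successor relation on $m_n$ numerals, and $P(\hat x_j,f)$ holds exactly when $f$ is the numeral $j$. By induction on derivations, every derivable $C$-fact is true of the computation on $w$. By induction on $t$, every true fact $C_b(t,s)$ with $t+s<m_n$ is derivable. At time $t$ the head is at a cell $s\le t$, so $\acc$ is derivable if and only if $w\in K$.
\end{proof}

\section{An algebra for each language}
We use a flat semilattice with extra operations. Two ideas come from McKenzie \cite{mck}, whose constructions also underlie \cite{koz}: the analysis of a subdirectly irreducible algebra through a minimal representation, and the use of operations that force such an algebra to be small when an unwanted pattern appears.

Let $\TT_0$ be the disjoint union of all word structures on a three-element set. Let $\TT$ have universe $T=T_0\times\{0,1\}$, with relations read from the first coordinate, and write $\hat x$ for the second coordinate of $x\in T$. For any word structure $\XX$, with $I=\hom(\XX,\TT)$, the natural map $\XX\to\TT^I$ is an embedding. Indeed, we may keep any two points and merge all others into a third. The resulting elements $\hat x\in\{0,1\}^I$ are free generators, because second coordinates can be chosen at will.

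Let $W$ be the finite set of all possible facts with arguments in $\{0,1\}$, including $\acc$. A fact over $\{0,1\}^I$ is then an element of $W^I$ with the same predicate at every coordinate. The algebra $\bA_K$ has universe
\[
A=T\sqcup W\sqcup\{*,\infty\}.
\]
We regard the relations of $\TT$ as relations on $A$. A \emph{guard} is one of the following implications $\pi(\bar x)\to\gamma(\bar x)$:
\begin{itemize}
\item an implication from \eqref{eq:clean};
\item $x\in T\to\text{true}$, or $R(\bar x)\to\text{true}$ with $R\in\{\first,\last,E_0,E_1\}$;
\item the \emph{acceptance guard} $x=\acc\to\text{false}$.
\end{itemize}
The operations are the constant $\infty$ and the following.
\begin{enumerate}
\item The meet, with $x\wedge x=x$ and $x\wedge y=\infty$ for $x\ne y$.
\item For each rule of Section~\ref{sec:boolean}, a \emph{rule operation}. It has an argument for each of the variables $x,y$ that occurs, and one for each fact in the premise. If its arguments form an instance of the premise over $\TT$ and $\{0,1\}$, it returns the conclusion. Otherwise it returns $\infty$. This is well defined, as each Boolean variable occurs by itself as an argument in the premise.
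\item For each guard $\kappa=(\pi\to\gamma)$ and each $c\in A$,
\[
g_{\kappa,c}(\bar x,e,y,z)=\begin{cases}\infty&\text{if $\pi(\bar x)$ fails,}\\ z&\text{if $\pi(\bar x)$ holds, $\gamma(\bar x)$ fails and $e=c$,}\\ y&\text{otherwise.}\end{cases}
\]
\item For each $c\in A$,
\[
h_c(w,e,y,z)=\begin{cases}\infty&\text{if $w\notin W$,}\\ w\wedge z&\text{if $w\in W$ and $e=c$,}\\ w\wedge y&\text{otherwise.}\end{cases}
\]
\end{enumerate}
Call an element of $A^I$ \emph{total} if none of its coordinates is $\infty$. A rule operation takes a total value in $\bA_K^I$ exactly when it carries out an application of its rule over $\TT^I$ and $\{0,1\}^I$.

For a clean $\XX$, define an algebra $\bD^*(\XX)$ on $X\sqcup\{*,\infty\}$. The meet is as in (1). We put $g_{\kappa,c}(\bar x,e,y,z)=y$ when $\kappa$ is not the acceptance guard and $\bar x$ is a tuple from $X$ satisfying $\pi$ in $\XX$, reading $x\in T$ as $x\in X$. All other values of the operations are $\infty$. Let $\bD(\XX)$ be the subalgebra on $X\cup\{\infty\}$. The guards with conclusion ``true'' allow $\XX$ to be read from the tables of either algebra.

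\begin{lem}\label{lem:collapse}
Let $\bB\le\bA_K^I$, and let $\XX$ be induced by $\TT^I$ on $B\cap T^I$. Suppose that $\XX$ is clean and that the constant tuple $\acc$ is not in $B$. Let $p\in B\setminus W^I$ be total. Then merging all elements outside $X\cup\{p\}$ gives a homomorphism onto $\bD(\XX)$ if $p\in X$, and onto $\bD^*(\XX)$ otherwise.
\end{lem}
\begin{proof}
A meet of distinct elements is not total. Values of the operations (2) and (4) lie in $(W\cup\{\infty\})^I$, so are outside $X\cup\{p\}$. If $\pi(\bar x)$ fails at some coordinate, then $g_{\kappa,c}(\bar x,e,y,z)$ is not total. If it holds everywhere, then $\kappa$ is not the acceptance guard and $\bar x$ satisfies $\pi$ in $\XX$. In this case $\gamma(\bar x)$ holds, so the value is $y$.
\end{proof}

\begin{lem}\label{lem:in}
If $\XX$ is clean and spells no word in $K$, then $\bD^*(\XX)$ and $\bD(\XX)$ lie in $\V(\bA_K)$.
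\end{lem}
\begin{proof}
Embed $\XX$ in $\TT^I$ with $I=\hom(\XX,\TT)$, and let $\bB\le\bA_K^I$ be generated by $X$ and the constant tuple $*$. Every total element of $B$ lies in $X\cup\{*\}$ or is a derivable fact, by induction on its generation. For rule operations this is clear. A total value of $\wedge$ or $h_c$ equals its first argument. If $g_{\kappa,c}(\bar x,e,y,z)$ is total, then $\pi(\bar x)$ holds everywhere. As $\acc$ is not derivable (Lemma~\ref{lem:program}), the tuple $\bar x$ comes from the clean structure $\XX$, and the value is $y$. Now apply Lemma~\ref{lem:collapse} with $p=*$.
\end{proof}

\begin{lem}\label{lem:si}
Every finite subdirectly irreducible $\bS\in\V(\bA_K)$ with $|S|>|A|$ is isomorphic to $\bD(\XX)$ or $\bD^*(\XX)$, for a clean $\XX$ that spells no word in $K$.
\end{lem}
\begin{proof}
Write $\bS=\bB/\theta$, with $\bB\le\bA_K^I$ and $I$ finite and as small as possible. The monolith of $\bS$ contains a pair $b<a$ in the semilattice order. Let $p$ be the least element of the $\theta$-class $a$, and choose $q$ in the class $b$. Then $q\not\geq p$. Any congruence strictly above $\theta$ identifies $p$ and $q$, which gives the following.
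\begin{enumerate}
\item[$(\dagger)$] If $U$ contains $p$ but not $q$, and is a union of classes both of $\theta$ and of a congruence $\eta$, then $\eta\subseteq\theta$.
\end{enumerate}
For $J\subseteq I$, let $U_J$ be the set of elements of $B$ agreeing with $p$ on $J$. If $U_J$ is a union of $\theta$-classes and omits $q$, then $\theta$ contains the kernel of the projection to $J$ by $(\dagger)$, so $J=I$ by minimality.

Apply this first to $J=\{i\mid p(i)\ne\infty\}$. Here $U_J=\{y\mid y\geq p\}$. It is a union of $\theta$-classes, because $y'\mathrel\theta y\geq p$ implies $y'\wedge p\mathrel\theta p$, and so $y'\geq p$. Thus $p$ is total and $\{p\}$ is a $\theta$-class.

Next, there is no partition of $I$ into nonempty sets $J,J'$ for which some polynomial $s$ of $\bB$ satisfies
\begin{equation}\label{eq:split}
s(y,z)=p\iff y\in U_J\text{ and }z\in U_{J'}.
\end{equation}
Otherwise $U_J=\{y\mid s(y,p)=p\}$ and $U_{J'}=\{z\mid s(p,z)=p\}$ would be unions of $\theta$-classes, and one of them would omit $q$.

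As $|B|>|A|$, there is a nonconstant $e\in B$. If $p\in W^I$, then $h_c(p,e,y,z)$ satisfies \eqref{eq:split} for any value $c$ of $e$. So $p\notin W^I$. Suppose that the premise of a guard $\kappa$ holds everywhere at a tuple $\bar x$ from $B$, while its conclusion fails at a coordinate $i$. With $c=e(i)$, the polynomial $g_{\kappa,c}(\bar x,e,y,z)$ satisfies \eqref{eq:split}, where $J'$ is the set of coordinates at which the conclusion fails and $e$ equals $c$. So this does not occur either.

Hence the structure $\XX$ on $B\cap T^I$ is clean and $\acc\notin B$. Every fact derivable from $\XX$ over $\{0,1\}^I$ lies in $B$, so $\XX$ spells no word in $K$, by Lemma~\ref{lem:program}.

By $(\dagger)$, the kernel of the map in Lemma~\ref{lem:collapse} is contained in $\theta$. For equality we must show that each $x\in X$ is alone in its $\theta$-class. If not, taking a meet gives a nontotal $x'$ with $x'\mathrel\theta x$. For the guard $\kappa=(x\in T\to\text{true})$, the element $g_{\kappa,c}(x,p,p,p)=p$ is then related to the nontotal element $g_{\kappa,c}(x',p,p,p)$, a contradiction.
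\end{proof}

\begin{thm}\label{thm:universal}
For every language $L\in\texttt{2EXPTIME}$ there is a finite algebra $\bA$ such that
\begin{enumerate}[\rm(i)]
\item $L$ has a many-one reduction to $\vm(\bA)$;
\item $\vm(\bA)$ has a conjunctive reduction to $L$, that is, one that either rejects outright or accepts exactly when every word on a computed list lies in $L$.
\end{enumerate}
The algebra can be computed from a machine for $L$ and its time bound.
\end{thm}
\begin{proof}
We may assume that $L\subseteq\{0,1\}^*$. For a sufficiently large polynomial $f$, the language $K=\{w10^{f(|w|)}\mid w\notin L\}$ meets the time bound of Section~\ref{sec:boolean}. Put $\bA=\bA_K$.

(i) For a word $v$, let $\XX_v$ be the clean structure consisting of a single path that spells $v$. The algebra $\bD^*(\XX_v)$ is subdirectly irreducible. Indeed, by taking meets, any nontrivial congruence identifies some other element with $\infty$. If that element is $x\in X$, then the term $g_{\kappa,c}(x,*,*,*)$, with $\kappa$ as at the end of the last proof, identifies $*$ with $\infty$. By Lemmas~\ref{lem:in} and~\ref{lem:si}, for $|v|\geq|A|$ we have $\bD^*(\XX_v)\in\V(\bA)$ if and only if $v\notin K$. So map $w$ to $\bD^*(\XX_v)$ with $v=w10^{f(|w|)}$, treating the finitely many short words separately.

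(ii) An input $\bB$ can be subdirectly decomposed in polynomial time, as is well known. For each pair $a\ne b$, greedily find a congruence maximal with respect to omitting $(a,b)$. The quotients are subdirectly irreducible, and $\bB\in\V(\bA)$ exactly when all of them lie in $\V(\bA)$. Those with at most $|A|$ elements are checked against a finite table. For each of the others, read off $\XX$, and reject unless $\XX$ is clean and the quotient is $\bD(\XX)$ or $\bD^*(\XX)$. If $\XX$ spells a word $w10^{f(|w|)}$, put $w$ on the list. Lemmas~\ref{lem:in} and~\ref{lem:si} show that this is correct.
\end{proof}

\begin{cor}
\begin{enumerate}[\rm(i)]
\item A language is polynomial time Turing equivalent to $\vm(\bA)$ for some finite algebra $\bA$ if and only if it lies in \texttt{2EXPTIME}.
\item Each of the classes $\Sigma^p_n$, $\Pi^p_n$, \texttt{DP}, \texttt{PSPACE}, \texttt{EXPTIME}, \texttt{NEXPTIME}, \texttt{EXPSPACE} and \texttt{2EXPTIME} has a many-one complete problem of the form $\vm(\bA)$.
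\item It is undecidable whether a finite algebra $\bA$ has $\vm(\bA)\in\texttt{P}$.
\end{enumerate}
\end{cor}
\begin{proof}
Part (i) combines the theorem with the upper bound of \cite{BS}. The classes in (ii) have complete problems and are closed under conjunctive reductions. For (iii), fix $L\in\texttt{EXPTIME}\setminus\texttt{P}$. Given a machine, apply the theorem to the set of $w\in L$ for which that machine runs at least $|w|$ steps on blank tape. This set is finite if the machine halts, and is $L$ otherwise.
\end{proof}

\part{Variety membership for monoids}\label{part:three}
A monoid has no room for guard operations, so we now control identities instead of subdirectly irreducible algebras. We build a monoid whose identities reverse edges of a graph encoded in a word. Edges can usually be reversed one at a time, by identities of bounded length. The exception is a directed cycle, which must be reversed all at once. A Turing machine will determine which such cycles exist.

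\section{Words that encode graphs}
Fix colours $1,\dots,d$, some of which are designated \emph{reversible}. A \emph{coloured graph} is a finite linearly ordered set with a loopless symmetric edge relation for each colour. Fix a finite set $\cF$ of connected coloured graphs, each with at most $r$ vertices, where $r\geq1$. A \emph{circuit} is a coloured graph on at least three vertices in which each colour is a matching, no induced subgraph is a copy of a member of $\cF$, and the reversible edges form a Hamiltonian cycle.

Put $N=2d+2$. A letter is \emph{full} in a word $u$ if it occurs exactly $N$ times, and \emph{heavy} if it occurs more often. A word is \emph{limited} if it has no heavy letters. We write $u^\circ$ for the result of deleting the heavy letters, and $u[Y]$ for the \emph{restriction} obtained by deleting all letters outside $Y$. The identities
\begin{equation}\label{eq:heavy}
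xt_1x\cdots t_Nx\approx t_1\cdots t_Nx^{N+1},\qquad x^{N+1}t\approx tx^{N+1},\qquad x^{N+1}\approx x^{N+2}
\end{equation}
rewrite $u$ as $u^\circ$ followed by the $(N+1)$st powers of its heavy letters, in any order. Reductions of this kind are familiar from Jackson and Sapir \cite{JS}.

Let $u$ be limited. For $0\le c\le d$, the \emph{$c$-foot} of a full letter is the pair consisting of its occurrences numbered $2c+1$ and $2c+2$. For distinct full letters write $x\to_cy$ if their $c$-feet form a factor $xyxy$ of $u[x,y]$. Call $x$ and $y$ \emph{twins} if $x\to_0y$ or $y\to_0x$. An \emph{arc} is an instance of $x\to_cy$ with $c\geq1$ and $x,y$ not twins. Let $\Gamma(u)$ be the coloured graph on the full letters, ordered by first occurrence, whose edges are the arcs with direction ignored. A \emph{fork} is a pair of arcs $x\to_cy$ and $x\to_{c'}z$ with distinct reversible colours; we allow $y=z$.

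A \emph{block} is a nonempty word $X$ of distinct full letters whose $j$th occurrences form a factor $X$ of $u$, for every $j$. The letters of a block are mutual twins, and the maximal blocks partition the full letters. A full letter $x$ is \emph{regular} if it lies in a block $X$ such that:
\begin{itemize}
\item the $0$-feet of $X$ form a factor $XX$;
\item for each $c\geq1$ there is a word $Y_c$, either empty or a block disjoint from $X$, such that the $c$-feet of $X$ and $Y_c$ form a factor $XY_cXY_c$ or $Y_cXY_cX$.
\end{itemize}
Then $X$ consists of $x$ and its twins, and $Y_c$ consists of the $c$-neighbours of $x$. So $X$ is maximal. A nonempty $Y_c$ is also maximal, because one of its copies has $X$ on both sides.

Finally, a full letter $x$ is \emph{free} if all letters within distance $r$ of $x$ in $\Gamma(u)$ are regular, and $x$ lies in no induced copy of a member of $\cF$ on pairwise non-twin letters.

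\begin{lem}\label{lem:local}
A free letter is free in every restriction containing it. A full letter that is not free fails to be free in some restriction to at most $r+4$ letters containing it.
\end{lem}
\begin{proof}
Restriction preserves regularity and replaces $\Gamma(u)$ by an induced subgraph, which gives the first statement. For the second, it suffices to show that $x$ is regular if it is regular in all restrictions to at most four letters containing it.

Let $X$ consist of $x$ and the letters occurring between the two ends of its $0$-foot. Let $Y_c$ consist of the letters outside $X$ occurring between the ends of its $c$-foot. In any restriction where $x$ is regular, the blocks witnessing this are the traces of these sets. Consider the restrictions to $\{x,a,b,t\}$. If $a\ne b$ both lie in $X$, or both in $Y_c$, these show that $a$ and $b$ are full and alternate, and that anything between their $j$th occurrences is the $j$th occurrence of a letter from the same set. So $X$ and each nonempty $Y_c$ are blocks. The same restrictions show that anything between two occurrences in the $c$-feet of $X\cup Y_c$ also belongs to these feet, so the feet form a factor. Restriction to two letters shows that it has the required shape.
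\end{proof}

Call limited words $u$ and $v$ \emph{similar} if the following hold.
\begin{enumerate}
\item[(S1)] Each letter occurs equally often in both, and each $v[x,y]$ arises from $u[x,y]$ by reversing some arcs of reversible colour, that is, by interchanging the corresponding factors $xyxy$ and $yxyx$.
\item[(S2)] They have the same free letters, and both ends of each reversed arc are free.
\item[(S3)] They have the same forks.
\end{enumerate}
This is an equivalence relation. Condition (S1) implies that $u$ and $v$ have the same twins and the same graph. Put $k=r+5$. By Lemma~\ref{lem:local}, two limited words are similar whenever all their restrictions to at most $k$ letters are similar.

Extend similarity to arbitrary words by requiring that they have the same heavy letters and that $u^\circ$ be similar to $v^\circ$. Let $\bM$ be the quotient of the free monoid on $k$ letters that identifies $u$ and $v$ when $puq$ and $pvq$ are similar for all $p,q$. Then $\bM$ satisfies \eqref{eq:heavy}. So it is finite and aperiodic, and it can be computed from $\cF$ by working with the finitely many normal forms for \eqref{eq:heavy}. Monoid identities are preserved by restriction, so we have:
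\begin{equation}\label{eq:similar}
\text{if $\bM\models u\approx v$, then $u$ and $v$ are similar and $\bM\models u^\circ\approx v^\circ$.}
\end{equation}

We also need a supply of identities. A \emph{square} is a factor $XX$ or $XYXY$ formed by the $c$-feet of one or two maximal blocks. Two squares sharing an occurrence coincide, since both contain the two copies of some block and whatever lies between them. A \emph{move} on a limited word replaces some squares $XYXY$ by $YXYX$, subject to two conditions: these squares have reversible colours and consist of free letters, and the set of forks does not change.

\begin{lem}\label{lem:move}
If a move takes $u$ to $v$, then $\bM\models u\approx v$.
\end{lem}
\begin{proof}
We first show that $u$ and $v$ are similar. Conditions (S1) and (S3) are immediate, and for (S2) it suffices to check that the regular letters are the same. Each block $X$ in a changed square contains all twins of its letters, so any block of $u$ or $v$ lies within $X$ or is disjoint from it. Hence $u$ and $v$ have the same blocks. Every square of either word is one of the changed squares or is disjoint from them. So regularity is unchanged.

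Now let $\theta$ be a substitution and let $p,q$ be words. The words $p\theta(u)q$ and $p\theta(v)q$ have the same heavy letters. Erase these from $p$, $q$ and the values of $\theta$. It suffices to show that the resulting words differ by a move, which may change nothing.

If $x$ is full in $u$, then $\theta(x)$ now consists of distinct full letters that arise in no other way; call them the \emph{children} of $x$. Children of one letter are twins, and children of two distinct letters have the same two-letter restriction as their parents. If $x$ is regular, with blocks $X$ and $Y_c$, then its children are regular, with blocks $\theta(X)$ and $\theta(Y_c)$. In particular their neighbours are children of neighbours of $x$. It follows that children of free letters are free. Each changed square becomes either an unchanged factor or a changed square of free letters. A fork containing a reversed arc is centred at a child of a free letter, so it comes from a fork amongst the parents and is preserved.
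\end{proof}

\section{Circuits and membership}

\begin{pro}\label{pro:easy}
If circuits have bounded size, then $\vm(\bM)$ is in \texttt{P}.
\end{pro}
\begin{proof}
We show that every identity of $\bM$ follows from \eqref{eq:heavy} and identities of $\bM$ of bounded length. These can be tested in polynomial time. By \eqref{eq:similar} it suffices to consider an identity $u\approx v$ between distinct limited words.

A word is determined by its two-letter restrictions, so some arc is reversed. The ends of a reversed arc are regular in both words, and their maximal blocks are their twin classes. So the arc lies in a square $XYXY$ of $u$ that becomes $YXYX$ in $v$, and we may speak of reversed arcs between blocks. Condition (S3) has two consequences for a reversed arc $X\to Y$ of $u$. First, no other reversible arc leaves $X$ in $u$, or a fork would be lost. Second, any reversible arc leaving $Y$ in $u$ is also reversed, or a fork would be gained.

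Following arcs forwards, we find either a reversed arc whose head has no outgoing reversible arc, or a directed cycle of reversed arcs. Let $u_1$ result from reversing just this arc or cycle. Each block involved has at most one outgoing reversible arc, both before and after, so this is a move. For a cycle of length at least three, one letter from each block induces a circuit. Hence the move involves a bounded number of blocks.

A block of regular letters has at most $d$ neighbouring blocks. So boundedly many maximal blocks lie within distance $r+1$ of those involved. In $u$ and $u_1$, replace each of these blocks by a single letter, and replace each maximal factor made of other letters by its own new letter, used once. The resulting words have bounded length. Letters within distance $r$ remain regular, and the graph is an induced subgraph of $\Gamma(u)$, so these words again differ by a move. By Lemma~\ref{lem:move} they form an identity of $\bM$, and $u\approx u_1$ is an instance of it. The identity $u_1\approx v$ reverses fewer arcs, and induction completes the proof.
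\end{proof}

A \emph{constraint network} on a circuit $G$ consists of pairwise disjoint finite domains $D_x$ for its vertices, and a set of allowed pairs for each edge. A \emph{solution} selects one value from each domain so that every edge receives an allowed pair.

\begin{pro}\label{pro:hard}
From a circuit $G$ and a constraint network on it, one can compute in polynomial time a monoid that lies in $\V(\bM)$ if and only if the network has no solution.
\end{pro}
\begin{proof}
Orient the edges of $G$, with the reversible ones running around the cycle. Put $u_G=u_0u_1\cdots u_d$, where $u_0$ lists $xx$ for each vertex in order, and $u_c$ lists $xyxy$ for each $c$-edge $x\to y$ and $xx$ for each vertex on no $c$-edge. Then $\Gamma(u_G)=G$ and every letter is free. Reversing the whole cycle is a move, as there are no forks before or after. So $\bM$ satisfies the corresponding identity $u_G\approx v_G$.

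Let $K$ be the set of words obtained from $u_G$ by replacing each listed factor $xyxy$ by $abab$ for an allowed pair $(a,b)$, and each listed $xx$ by $aa$ with $a\in D_x$. The choices are made independently for the different factors. Let $\bS$ be the syntactic monoid of $K$.

A nonempty factor $f$ of a word in $K$ projects to a factor of $u_G$, which occurs in at most $N$ positions. The syntactic class of $f$ is determined by this projection, the first three and last three letters of $f$, and the set of those positions at which $f$ occurs in words of $K$. All nonfactors form a single class. So $\bS$ has polynomial size. It can be computed in polynomial time as the transition monoid of the minimal automaton of $K$.

A solution gives a substitution taking $u_G$ into $K$ and $v_G$ outside $K$, so in that case $\bS\notin\V(\bM)$. Suppose there is no solution. We claim that $\bM\models w\approx w'$ with $w\in K$ forces $w'=w$. The word $w$ is limited, and a letter from $D_x$ is full exactly when it replaces every occurrence of $x$. If $w'\ne w$, then by \eqref{eq:similar} some arc $a\to b$ is reversed, and it lies over a cycle edge. The letter $b$ is regular and has no twins. So in the factor $bebe$ over the next cycle edge, $e$ is full. By (S3), the arc $b\to e$ is reversed too. Continuing around the cycle, we find a full letter in every domain. These letters form a solution, a contradiction.

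So $K$ is a union of classes of the fully invariant congruence defined by $\bM$. That congruence is therefore contained in the syntactic congruence of $K$, and $\bS\in\V(\bM)$.
\end{proof}

\begin{lem}\label{lem:conp}
The problem $\vm(\bM)$ is in co-\texttt{NP}.
\end{lem}
\begin{proof}
Suppose that $\bS$ satisfies \eqref{eq:heavy} but fails an identity of $\bM$. Identify the variables that receive equal values, and then delete heavy letters. We obtain a failing identity $u\approx v$ of $\bM$ between limited words of length at most $N|S|$, with equal letter counts. This identity and its assignment form the certificate.

To verify that $\bM\models u\approx v$, it suffices to test the restrictions to at most $kN$ variables. Indeed, in an instance $p\theta(u)q$ over $k$ letters, at most $kN$ variables contribute a letter that is not heavy. The other variables may be deleted, provided that we append the $(N+1)$st powers of the heavy letters to $q$.
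\end{proof}

\section{Failure of dichotomy}
Let $\mathcal T$ be a deterministic machine that runs forever on an initially blank, right-infinite tape. Suppose that some states, other than the initial one, are marked \emph{green}.

\begin{thm}\label{thm:green}
From $\mathcal T$ one can compute a finite aperiodic monoid $\bM_{\mathcal T}$ with $\vm(\bM_{\mathcal T})$ in co-\texttt{NP}, such that
\begin{enumerate}[\rm(i)]
\item if $\mathcal T$ is green at only finitely many times, then $\vm(\bM_{\mathcal T})$ is in \texttt{P};
\item if $\mathcal T$ is green at all but finitely many times, then $\vm(\bM_{\mathcal T})$ is co-\texttt{NP}-complete.
\end{enumerate}
\end{thm}
\begin{proof}
Let $c_t$ be the word of length $t+1$ coding the configuration at time $t$, and put
\[
s_1s_2s_3\cdots=\$\,c_0\,\#\,c_1\,\#\,c_2\cdots.
\]
Let $\delta$ be the local transition function, treating $\$$ and $\#$ as blanks. A \emph{diagram} is a finite linearly ordered set with directed edges of three kinds, $\nxt$, $\upp$ and $\mate$, and with a labelling $\lambda$ by the symbols above and a new symbol $*$. Write $x^+$ and $x^-$ for the $\nxt$-successor and predecessor of $x$. We impose the following rules, whenever the vertices mentioned exist.
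\begin{enumerate}
\item[(R1)] Each vertex has at most one outgoing and one incoming $\nxt$-edge. If $x^+<x$, then $\lambda(x^+)=\$$.
\item[(R2)] If $\lambda(x)=\$$, then $\lambda(x^+)=c_0$, $\lambda(x^{++})=\#$, $\upp(x,x^{++})$ and $\mate(x,x^-)$.
\item[(R3)] If $\upp(x,y)$, $\lambda(x^+)\ne\#$ and $\lambda(y^+)\ne*$, then $\upp(x^+,y^+)$ and $\lambda(y^+)=\delta(\lambda(x),\lambda(x^+),\lambda(x^{++}))$.
\item[(R4)] If $\upp(x,y)$, $\lambda(x^+)=\#$ and $\lambda(y^+)\ne*$, then $\lambda(y^+)=\delta(\lambda(x),\Box,\Box)$. If also $\lambda(y^{++})\ne*$, then $\lambda(y^{++})=\#$ and $\upp(x^+,y^{++})$.
\item[(R5)] Suppose $\mate(x,y)$. If $\lambda(x^+)\ne*$, then $\mate(x^+,y^-)$. If $\lambda(x^+)=*$, then $y=x^+$ and $\lambda(x)$ contains a green state.
\end{enumerate}

We code diagrams as coloured graphs. A colour specifies the kind of an edge, its direction relative to the order, the labels of its ends, and an index from $1$ to $9$. The reversible colours are those of kind $\nxt$. If every vertex lies on at most five edges, the indices can be chosen greedily so that each colour is a matching. A conflict of labels, or a violation of a rule, is visible in a connected induced subgraph on at most five vertices. Let $\cF$ consist of all such subgraphs, and let $\bM_{\mathcal T}$ be the corresponding monoid. Lemma~\ref{lem:conp} gives the upper bound.

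(i) In a circuit, (R1) makes the $\nxt$-edges a directed Hamiltonian cycle whose least vertex $x_1$ has label $\$$. Put $x_{i+1}=x_i^+$ for all integers $i$. By induction using (R2)--(R4), we have $\lambda(x_i)=s_i$ for $i=1,2,\dots$ until a label $*$ is met. This must happen, because the labels are periodic while $\$$ occurs only once in $s_1s_2\cdots$. Let the first $*$ be at $x_{j+1}$. By (R2) and (R5) we have $\mate(x_i,x_{1-i})$ for $1\le i\le j$. Hence $x_{1-j}=x_{j+1}$ and $s_j$ contains a green state. So the circuit has at most $2j$ vertices. There are only finitely many such $j$, and Proposition~\ref{pro:easy} applies.

(ii) Suppose that $\mathcal T$ is green at time $n$, and let $s_j$ be the symbol of $c_n$ carrying the state. Then $j=O(n^2)$. Take a $\nxt$-cycle on $1,\dots,2j$, labelled $s_1,\dots,s_j,*,\dots,*$, with $\mate(i,2j+1-i)$ for $i\le j$. Amongst the first $j$ vertices, add an $\upp$-edge from each separator to the next separator, and from each cell of $c_t$ to the same cell of $c_{t+1}$. All rules hold, so this is a circuit. If $n\geq2m$, the first $m$ cells of $c_m,\dots,c_{2m-1}$ carry an $m\times m$ grid.

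We now use the standard encoding of cliques on a grid; compare Grohe \cite{gro}. Given a simple graph and a number $m$ no larger than its order, build such a circuit in polynomial time. Give the grid point $(i,i')$ a copy of the set of pairs $(a,b)$ of vertices, where $a=b$ if $i=i'$, and $a,b$ are adjacent otherwise. Require neighbours in a row to agree on $a$, and neighbours in a column to agree on $b$. Give the other vertices singleton domains, and leave the other edges unconstrained. The network has a solution exactly when the graph has an $m$-clique, so Proposition~\ref{pro:hard} gives co-\texttt{NP}-hardness.
\end{proof}

The last step is Ladner's delayed diagonalisation \cite{lad}. Bodirsky and Grohe \cite{BG} used it in a similar way, on sets of forbidden structures, for constraint problems with infinite templates. In the next two results, reducibility and hardness refer to Turing reductions.

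\begin{thm}\label{thm:ladner}
For any finite set $\mathcal L$ of decidable languages, there is a finite aperiodic monoid $\bM$ with $\vm(\bM)$ in co-\texttt{NP} such that, for each $L\in\mathcal L$,
\begin{enumerate}[\rm(i)]
\item $\vm(\bM)$ reduces to $L$ only if $L$ is \texttt{NP}-hard;
\item $L$ reduces to $\vm(\bM)$ only if $L\in\texttt{P}$.
\end{enumerate}
\end{thm}
\begin{proof}
By the usual self-printing construction, we may define a machine $\mathcal T$ that begins by writing its own description, with its green states marked. It then computes $\bM=\bM_{\mathcal T}$, so it can decide $\vm(\bM)$. For each clocked polynomial time oracle machine $Q$ in turn, and each $L\in\mathcal L$, it performs the following searches. The finitely many facts that determine which searches apply are built into $\mathcal T$.
\begin{itemize}
\item If $L$ is not \texttt{NP}-hard, it searches, using only green states, for an input on which $Q$ with oracle $L$ disagrees with $\vm(\bM)$.
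\item If $L\notin\texttt{P}$, it searches, using no green states, for an input on which $Q$ with oracle $\vm(\bM)$ disagrees with $L$.
\end{itemize}
If a search of the first kind never ends, then $\vm(\bM)$ reduces to $L$ and is co-\texttt{NP}-complete by Theorem~\ref{thm:green}(ii), so $L$ is \texttt{NP}-hard. If a search of the second kind never ends, then $L$ reduces to $\vm(\bM)$, which is in \texttt{P} by Theorem~\ref{thm:green}(i). Both are contradictions. So every search ends, and each potential reduction is refuted.
\end{proof}

\begin{cor}\label{cor:monoid}
Assume $\texttt{P}\ne\texttt{NP}$. The following hold in both the monoid and the semigroup signature.
\begin{enumerate}[\rm(i)]
\item There is a finite aperiodic monoid whose variety membership problem is in co-\texttt{NP}, but is neither in \texttt{P} nor co-\texttt{NP}-hard.
\item There are infinitely many such monoids whose variety membership problems are pairwise incomparable.
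\item It is undecidable whether a finite aperiodic monoid has its variety membership problem in \texttt{P}.
\end{enumerate}
\end{cor}
\begin{proof}
For (i), take $\mathcal L=\{\varnothing,\mathrm{3SAT}\}$ in Theorem~\ref{thm:ladner}. For (ii), repeatedly add to $\mathcal L$ the problems already obtained. For (iii), let $\mathcal T$ simulate a given machine in green states, and leave the green states permanently if that machine halts. By Theorem~\ref{thm:green}, $\vm(\bM_{\mathcal T})$ is in \texttt{P} exactly when it halts.

The identities of $\bM_{\mathcal T}$ have the same letters on both sides and are closed under deletion of letters. So a semigroup satisfies them exactly when it does so with an identity element adjoined. Hence the problems in the two signatures are equivalent.
\end{proof}

The circuits of Theorem~\ref{thm:green} accept arbitrary constraint networks, so they do not allow the precise control achieved in Part~\ref{part:two}. This leaves the following question.

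\begin{problem}
Is every language in \texttt{NP} polynomial time Turing equivalent to $\vm(\bS)$ for some finite semigroup $\bS$?
\end{problem}

\end{document}
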